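\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbb W}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Dp}{\mathfrak D_p}
\newcommand{\ua}{\boldsymbol\alpha}
\newcommand{\ub}{\boldsymbol\beta}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\dR}{\mathrm{dR}}
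\newcommand{\st}{\mathrm{st}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\val}{val}

\title[Algebraicity at every prime]{Algebraicity at Every Prime for Hypergeometric Series and Series of Geometric Origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caruso and F\"urnsinn proved that a hypergeometric series with rational parameters is algebraic modulo every prime at which it can be reduced. We extend this to all power series of geometric origin and to all prime powers. The degree modulo $p^s$ is at most $p^{cs}$, with $c$ independent of $p$ and $s$. This proves the conjecture of Adamczewski and Delaygue for such series, with no exceptional prime. For hypergeometric series we give an explicit bound and show that it is attained.
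\end{abstract}

\maketitle

\section{Introduction}

A series $f\in\Qbar\ps x$ is \emph{D-finite} when its derivatives span a finite-dimensional space $M_f$ over $\Qbar(x)$. A \emph{Picard--Fuchs module} is a space $H^i_{\dR}(X/\Qbar(x))$, with $X$ smooth and proper over $\Qbar(x)$, endowed with the Gauss--Manin connection. Following Andr\'e \cite[Chapter~II]{And89}, we say that $f$ is \emph{of geometric origin} if every composition factor of the differential module $M_f$ is a subquotient of a Picard--Fuchs module. Such series are G-functions, and the Bombieri--Dwork conjecture predicts that there are no other G-functions.

Algebraic series and their diagonals are of geometric origin. So are, when $n=m$, the \emph{hypergeometric series}
\[
\HH(\ua,\ub;x)=\sum_{k\ge0}\frac{(\ua)_k}{(\ub)_k}\,x^k,
\qquad \ua\in\Q^n,\quad \ub\in\Q^m .
\]
Here $(\gamma)_k=\gamma(\gamma+1)\cdots(\gamma+k-1)$ and $(\ua)_k=\prod_i(\alpha_i)_k$. Throughout, no parameter is a nonpositive integer.

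Although these series are mostly transcendental, their reductions modulo primes tend to be algebraic. For diagonals this goes back to Furstenberg and Deligne \cite{Fur67,Del84}, and degree bounds are given in \cite{AB13,ABC26}. Adamczewski and Delaygue conjectured that, for a G-function $f$ with coefficients in a number field, $f\bmod\pp$ is algebraic of degree less than $p^c$ for \emph{almost all} primes $\pp$ at which $f$ is integral. Here $p$ is the residue characteristic and $c$ depends only on $f$ \cite[Conjecture~1.1]{Var21}.

The general tool available is Christol's theorem \cite{Chr86}, made quantitative by Vargas-Montoya \cite{Var21}. It applies when the differential equation has a Frobenius structure at $p$. Picard--Fuchs modules have one for almost all $p$, but it can fail to exist at primes of bad reduction. Even at good primes, passing to subquotients requires a control of the period of that structure, as discussed in \cite[Section~3]{Var21}.

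More is known for hypergeometric series. Degree bounds for $n=m$ and large $p$ appear in \cite{Var21,Var24}. Caruso, F\"urnsinn and Vargas-Montoya \cite{CFV25} improved them to $q^n$, for an explicit power $q$ of $p$, when $p$ exceeds a bound depending on the sizes and denominators of the parameters. Caruso and F\"urnsinn \cite[\S3.3]{CF26} then removed all restrictions: $\HH(\ua,\ub;x)\bmod p$ is algebraic at \emph{every} prime where it is defined. Their proof rests on explicit congruences for Pochhammer symbols. It gives the degree bound $p^{|Y|+1}$, where $Y$ is a set of auxiliary parameters whose size is not bounded in terms of $n$ and $m$.

\subsection*{Our contributions}

We show that the absence of exceptional primes is a general phenomenon. Our main result (Theorem~\ref{th:main}), stated here for rational coefficients, is the following.

\begin{quote}\itshape
Let $f\in\Q\ps x$ be of geometric origin. There is an integer $c$ such that, for every prime $p$ with $f\in\Z_{(p)}\ps x$ and every $s\ge1$, the series $f\bmod p^s$ is algebraic of degree at most $p^{cs}$, and its coefficients form a $p$-automatic sequence.
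\end{quote}

The degree modulo $p^s$ is a number of Galois conjugates (Definition~\ref{def:deg}), and it is the usual degree when $s=1$. The theorem holds over number fields, so it proves the Adamczewski--Delaygue conjecture for series of geometric origin, with ``all'' in place of ``almost all''. It also implies the theorem of \cite{CF26}, including the case $n\ne m$ (Corollary~\ref{cor:twist}).

The key step is a substitute for the Frobenius structure at bad primes. From the $p$-adic monodromy theorem over imperfect residue fields, we deduce that such a structure appears after a change of variable congruent to $x\mapsto x^{p^a}$ (Subsection~\ref{ssec:gauss}). For bounded solutions this change of variable can be undone at no cost (Subsection~\ref{ssec:mahler}), which is why $c$ does not depend on $p$.

For hypergeometric series, an elementary argument gives more (Subsection~\ref{ssec:hyp}). Let $N$ be the larger of the numbers of $p$-integral top and bottom parameters. Let $q>1$ be the least power of $p$ that permutes each of these two families modulo $\Z$. Then, at every prime of reduction,
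\[
\deg\big(\HH(\ua,\ub;x)\bmod p^s\big)\le q^{Ns}.
\]
Equality occurs for every $p$, every power $q\ge5$ of $p$, every $N$ prime to $p$ and all $s$ (Subsection~\ref{ssec:opt}).

We do not settle the Adamczewski--Delaygue conjecture for arbitrary G-functions. By our theorem, it follows from the Bombieri--Dwork conjecture. For arbitrary D-finite series in $\Z\ps x$, algebraicity modulo every prime is false (Remark~\ref{rem:false}).

\section{Frobenius structures (the $p$-adic picture)}

In this section, $K$ is a finite Galois extension of $\Q_p$, with uniformizer $\pi$ and residue field $\kappa$. We choose $\sigma\in\Gal(K/\Q_p)$ lifting the $p$-th power map of $\kappa$. Let $E=E_K$ be the completion of $K(x)$ for the Gauss norm. It is contained in the field
\[
\E=\E_K=\Big\{\sum_{i\in\Z}a_ix^i:\ a_i\in K,\ \sup_i|a_i|<\infty,\ \lim_{i\to-\infty}a_i=0\Big\}.
\]
Both fields are complete with uniformizer $\pi$, and their residue fields are $\kappa(x)$ and $\kappa\ls x$. Both are stable under $\partial=d/dx$ and under the Frobenius lift
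\[
\varphi\Big(\sum a_ix^i\Big)=\sum\sigma(a_i)x^{pi}.
\]
A bar denotes reduction modulo $\pi$. Finite-dimensional $E$-subspaces of $\E$ are closed, since $E$ is complete.

\subsection{De Rham local systems}

Let $U$ be a nonempty open subscheme of $\mathbb A^1_K$. By a local system on $U$ we mean a continuous $\Q_p$-representation of its \'etale fundamental group. We use four results on de Rham local systems.

\begin{itemize}
\item[(D1)] There is a rank-preserving tensor functor $D$ from de Rham local systems on $U$ to algebraic vector bundles with regular connection. It comes with a functorial isomorphism
\[
H^1_{\et}(U_{\bar K},\LL)\otimes_{\Q_p}B_{\dR}\simeq H^1_{\dR}(U,D(\LL))\otimes_KB_{\dR}
\]
\cite[Theorem~1.1]{DLLZ}.
\item[(D2)] If $g:X\to U$ is smooth and proper, then $R^ig_*\Q_p$ is de Rham and its image under $D$ is the Gauss--Manin connection \cite[Theorem~1.10]{Sch13}. This identification is algebraic: both sides are regular with rational exponents, so their canonical extensions agree \cite[Theorem~1.7]{DLLZ} and GAGA applies.
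\item[(D3)] A local system whose stalk at one closed point is de Rham is de Rham \cite[Theorem~3.9]{LZ17}.
\item[(D4)] The \'etale cohomology of a de Rham local system, with compact support along part of the boundary, is a de Rham representation \cite{LLZ}. Apply this to $U\setminus\{u\}$, with compact support at a point $u\in U(K)$. It shows that the relative cohomology $H^1_{\et}(U_{\bar K},u;\LL)$ is de Rham.
\end{itemize}

Let $f$ be of geometric origin. Choose a number field $F'$, an open $U\subset\mathbb A^1_{F'}$ and a point $u\in U(F')$ such that the following objects are defined over $U$: the module $M_f$ with its element $f$, a composition series of $M_f$, and presentations of the factors as subquotients of Picard--Fuchs modules of smooth proper $U$-schemes.

\begin{proposition}\label{prop:envelope}
There is an integer $b$ with the following property. For every $p$, every $K$ and every embedding $F'\subset K$, the connection $M_f$ on $U_K$ is a subquotient of $D(\LL)$, for some de Rham local system $\LL$ of rank at most $b$. If $M_f$ is a subquotient of $H^i_{\dR}(X/\Qbar(x))$, one can take for $b$ the $i$-th Betti number of $X$.
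\end{proposition}

\begin{proof}
The last assertion is (D2). By induction on the length, it remains to treat an extension $0\to M'\to M\to M''\to0$, where $M'$ and $M''$ are subquotients of $A=D(\LL')$ and $B=D(\LL'')$, of ranks at most $b'$ and $b''$. We use a universal extension, in the spirit of Petrov \cite{Pet23}.

Since $U$ is an affine curve, $\Ext^1(B,A)=H^1_{\dR}(U_K,B^\vee\otimes A)$ is the cokernel of $\nabla$ on global sections. It is therefore right exact in both variables. Write $M'=A_1/A_0$ and $M''=B_1/B_0$. We pull $M$ back to $B_1$, lift it to an extension of $B_1$ by $A_1$, push it out to $A$, and prolong it to $B$. This shows that $M$ is a subquotient of an extension $C$ of $B$ by $A$.

Put $\LL_0=\LL''^\vee\otimes\LL'$. The class of $C$ also defines an extension $C'$ of $\OO_U$ by $D(\LL_0)=B^\vee\otimes A$. Then $C$ is the pushout of $B\otimes C'$ along the surjection $B\otimes B^\vee\otimes A\to A$. So $M$ is a subquotient of $B\otimes C'$.

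The point $u$ gives a decomposition $\pi_1(U_K)=\Pi\rtimes G_K$. The group $\Pi$ is free profinite on $e$ generators, where $e$ is the number of geometric points of $\mathbb A^1\setminus U$. Let $V$ be the stalk of $\LL_0$ at $u$, and let $Z$ be the space of continuous cocycles $\Pi\to V$. Then $\dim Z=e\dim V$. The group $G_K$ acts on $Z$ by $(gz)(\gamma)=g\,z(g^{-1}\gamma g)$. With this action $Z\simeq H^1_{\et}(U_{\bar K},u;\LL_0)$, because both classify torsors trivialized at $u$. By (D4), $Z$ is de Rham. The formulas
\[
\gamma(v,z)=(\gamma v+z(\gamma),\,z),\qquad g(v,z)=(gv,\,gz)\qquad(\gamma\in\Pi,\ g\in G_K)
\]
define an action of $\Pi\rtimes G_K$ on $V\oplus Z$, hence a local system $\WW\supset\LL_0$. It is de Rham by (D3).

A cocycle $z\in Z$ becomes the coboundary of $(0,z)$ in $V\oplus Z$. So $\LL_0\to\WW$ induces zero on $H^1_{\et}(U_{\bar K},-)$. By (D1), $D(\LL_0)\to D(\WW)$ induces zero on $H^1_{\dR}$. The pushout of $C'$ along this injection therefore splits, and $C'$ embeds in $D(\WW)\oplus\OO_U$.

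We conclude that $M$ is a subquotient of $D\big(\LL''\otimes(\WW\oplus\Q_p)\big)$. Its rank is at most $b''\big((e+1)b'b''+1\big)$, which does not depend on $p$.
\end{proof}

\subsection{The Gauss point}\label{ssec:gauss}

The field $E$ is the completed residue field of $U^{\mathrm{an}}$ at the Gauss point. A de Rham local system $\LL$ on $U$ thus gives a representation $V$ of $G_E$. Specializing the isomorphism $\LL\otimes\OO\mathbb B_{\dR}\simeq D(\LL)\otimes\OO\mathbb B_{\dR}$ at this point and taking invariants shows that $V$ is de Rham in Brinon's sense \cite{Bri06}, and that
\[
D_{\dR}(V)=E\otimes D(\LL)
\]
as differential modules. Restriction to such points is a standard device in relative $p$-adic Hodge theory; see for instance \cite{DMY26}.

Let $L/E$ be finite. Let $L_0\subset L$ be the fraction field of a Cohen subring, endowed with a Frobenius lift $\varphi$. We need the following facts on representations of $G_L$; see \cite{Bri06,Ohk13} for the period rings.

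\begin{itemize}
\item[(S1)] A de Rham representation becomes semistable over a finite extension \cite[Main Theorem]{Ohk13}.
\item[(S2)] If $V$ is semistable, $D_{\st}(V)$ is a differential module over $L_0$, and there are horizontal isomorphisms $\varphi^*D_{\st}(V)\simeq D_{\st}(V)$ and $L\otimes_{L_0}D_{\st}(V)\simeq D_{\dR}(V)$. On de Rham representations, $D_{\dR}$ commutes with finite extensions of $L$.
\item[(S3)] Semistability is independent of $L_0$, is preserved by finite extensions, and descends along finite unramified Galois extensions.
\end{itemize}

Since Cohen rings are not functorial, we recall why (S3) holds. Let $L'/L$ be finite, possibly trivial, and let $C\subset\OO_L$ and $C'\subset\OO_{L'}$ be any Cohen subrings. Choose $\iota:C\to C'$ lifting the inclusion of residue fields. Let $\theta$ and $\theta'$ be Fontaine's maps on $C\otimes A_{\inf}$ and $C'\otimes A_{\inf}$. For large $j$, the map $\psi=\iota\varphi^j\otimes\varphi^j$ satisfies $\theta'\psi(y)\equiv\theta(y)^{p^j}\pmod p$. Hence $\psi$ extends to the divided power envelopes, and then to a $G_{L'}$-equivariant ring map between the two rings $B_{\st}$. This gives the first two assertions. For $L'/L$ unramified, take $C'$ unramified over $C$. The ring $B_{\st}$ is then unchanged, and Hilbert's Theorem~90 gives the third.

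If $\lambda\in\OO_E$ is congruent to $x^{p^a}$ modulo $\pi$, the substitution $\lambda^*:y\mapsto y(\lambda)$ is an isometric $K$-algebra endomorphism of $\E$ that preserves $E$. We use the same notation for the pullback of differential modules.

\begin{proposition}\label{prop:frob}
Let $\LL$ be a de Rham local system on $U$, and put $D=E\otimes D(\LL)$. After replacing $K$ by a finite extension, there exist $a\ge0$ and $\lambda\in\OO_E$ such that
\[
\lambda\equiv x^{p^a}\pmod\pi
\qquad\text{and}\qquad
\varphi^*(\lambda^*D)\simeq\lambda^*D .
\]
\end{proposition}

\begin{proof}
By (S1) and (S3), $V$ is semistable over a finite Galois extension $L_1$ of $E$. By Epp's theorem \cite{Epp73}, there is a finite extension $K'/K$ such that $L_1K'$ has ramification index $1$ over $K'$. This remains true when $K'$ is enlarged \cite[\S1.2]{Ohk13}, so we may take $K'$ Galois over $\Q_p$. Replacing $K$ by $K'$, we may assume that $\pi$ is a uniformizer of $L_1$.

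We now remove the unramified part of $L_1$. Let $I\subset G_E$ be the inertia group. The surjection $G_E\to G_E/I=G_{\kappa(x)}$ has a continuous homomorphic section. Indeed, the subgroup fixing a compatible system of roots of $\pi$ of order prime to $p$ is an extension of $G_{\kappa(x)}$ by a pro-$p$ group. This extension splits because $\mathrm{cd}_p\,G_{\kappa(x)}\le1$ \cite[I.3.4, II.2.2]{Ser}.

Let $\Gamma$ be the image of a section. Since $I\cap G_{L_1}$ is normal in $G_E$, the product $(I\cap G_{L_1})\Gamma$ is an open subgroup. Let $L$ be its fixed field. The fields $L$ and $L_1$ have the same inertia group, so $LL_1$ is unramified over both. Hence $\pi$ is a uniformizer of $L$, and $V$ is semistable over $L$ by (S3).

As $G_L$ surjects onto $G_{\kappa(x)}$, the residue field of $L$ is purely inseparable over $\kappa(x)$. It is therefore $\kappa(x^{1/p^a})$ for some $a$. Let $t\in\OO_L$ lift $x^{1/p^a}$. The norm of $L$ induces the Gauss norm on $K(t)$. The closure of $K(t)$ has the same uniformizer and residue field as $L$, so it equals $L$. Thus $L$ is a copy of $E$ in the variable $t$, and $x=\lambda(t)$ with $\lambda(t)\equiv t^{p^a}\pmod\pi$.

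Let $K_0$ be the maximal unramified subfield of $K$. Take for $L_0$ the closure of $K_0(t)$, with $\varphi(t)=t^p$. By (S2),
\[
\lambda^*D=L\otimes_ED\simeq L\otimes_{L_0}D_{\st}(V|_{G_L}).
\]
The lift $\varphi$ of $L$ defined by $\sigma$ and $t\mapsto t^p$ extends that of $L_0$. So the Frobenius structure of $D_{\st}$ gives the required isomorphism.
\end{proof}

The change of variable cannot be omitted. If $D$ is spanned by the $x^{i/p}$ for $0\le i<p$, then $\varphi^*D$ is trivial while $D$ is not. Here $\lambda=x^p$ works.

\subsection{Mahler equations}\label{ssec:mahler}

Let $D$ be a differential module of rank $b$ over $E$. We write $\mathcal C(D)\subset\E$ for the sum of the images of all horizontal $E$-linear maps $D_1\to\E$, where $D_1$ runs over the differential submodules of $D$. The next lemma adapts Christol's argument \cite{Chr86,Var21} to subquotients.

\begin{lemma}\label{lem:coeff}
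The space $\mathcal C(D)$ is stable under $\partial$ and has dimension at most $b^2$ over $E$. If $\varphi^*D\simeq D$, it is also stable under $\varphi$.
\end{lemma}

\begin{proof}
Stability under $\partial$ is clear. The ring $\E\otimes_K\bar K$ is a differential field with constants $\bar K$. Let $\Omega$ be a Picard--Vessiot extension of it for $D$. The horizontal maps $D\to\Omega$ form a $\bar K$-space of dimension $b$. Restriction to a submodule $D_1$ of rank $b_1$ has a kernel of dimension at most $b-b_1$ and a target of dimension at most $b_1$. It is therefore surjective. So $\mathcal C(D)\otimes_K\bar K$ lies in the $(E\otimes_K\bar K)$-span of the $b^2$ entries of a fundamental matrix of $D$. This proves the bound.

If $\rho:D_1\to\E$ is horizontal, so is the map $\varphi^*D_1\to\E$ given by $y\otimes v\mapsto y\,\varphi(\rho(v))$. As $\varphi^*D_1$ is a submodule of $\varphi^*D$, we get $\varphi(\mathcal C(D))\subset\mathcal C(\varphi^*D)$. The last assertion follows.
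\end{proof}

\begin{proposition}\label{prop:mahler}
Assume that $\varphi^*(\lambda^*D)\simeq\lambda^*D$ for some $\lambda\in\OO_E$ with $\lambda\equiv x^{p^a}\pmod \pi$. Then $\mathcal C(D)$ is contained in a $\varphi$-stable $E$-subspace of $\E$ of dimension at most $b^2$.
\end{proposition}

\begin{proof}
Put $P'=\mathcal C(\lambda^*D)$ and $P=\{y\in\E:\lambda^*y\in P'\}$. Pulling back horizontal maps as above shows that $\mathcal C(D)\subset P$.

The elements $1,x,\dots,x^{p^a-1}$ form a basis of $E$ over $\lambda^*E$, and also of $\E$ over $\lambda^*\E$, as one checks modulo $\pi$. Hence $\lambda^*$ sends $E$-independent families to $E$-independent families. So $\dim_EP\le\dim_EP'\le b^2$.

We have $\partial(\lambda^*y)=(\partial\lambda)\,\lambda^*(\partial y)$ and $\partial\lambda\ne0$. So $P$ is stable under $\partial$.

Let $y\in P$, and let $y^\sigma$ be obtained by applying $\sigma$ to its coefficients. Then $\lambda^*(\varphi y)=y^\sigma(\lambda^p)$ and $\varphi(\lambda^*y)=y^\sigma(\varphi\lambda)$. Now $\lambda^p\equiv\varphi\lambda\pmod\pi$, and the operators $\partial^j/j!$ preserve $\OO_\E$. Taylor's formula therefore gives a convergent expansion
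\[
\lambda^*(\varphi y)=\sum_{j\ge0}(\lambda^p-\varphi\lambda)^j\cdot\varphi\Big(\lambda^*\frac{\partial^jy}{j!}\Big).
\]
Each term lies in $P'$ by Lemma~\ref{lem:coeff}, and $P'$ is closed. Hence $\varphi y\in P$.
\end{proof}

In particular, a series $f\in\Z_p\ps x\cap\mathcal C(D)$ satisfies a nontrivial Mahler equation $\sum_{i=0}^{b^2}a_i(x)f(x^{p^i})=0$ with $a_i\in E$. The exponent $a$ has disappeared from this conclusion.

\section{Reduction modulo prime powers}

\subsection{From Mahler equations to algebraicity}

Let $E^{\ur}\subset\E^{\ur}$ be the maximal unramified extensions of $E$ and $\E$. The map $\varphi$ extends uniquely to a Frobenius lift on both, and it commutes with $\Gal(E^{\ur}/E)$.

\begin{definition}\label{def:deg}
An element $f\in\OO_\E$ is \emph{algebraic modulo $\pi^s$} if its class in $\OO_{\E^{\ur}}/\pi^s$ lies in $\OO_{E^{\ur}}/\pi^s$. Its \emph{degree} $\deg_sf$ is then the number of conjugates of this class under $\Gal(E^{\ur}/E)$.
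\end{definition}

Since $\kappa\ls x$ is separable over $\kappa(x)$, these are the usual notions when $s=1$.

Fix $q=p^\ell$ and $\phi=\varphi^\ell$. The \emph{section operators} $\Lambda_0,\dots,\Lambda_{q-1}$ on $\E$ are defined by
\begin{equation}\label{eq:sections}
y=\sum_{j=0}^{q-1}x^j\,\phi(\Lambda_jy).
\end{equation}
They satisfy $\Lambda_j(y\,\phi(z))=\Lambda_j(y)\,z$. The arguments in the next proof are classical; compare \cite{Chr86}.

\begin{proposition}\label{prop:alg}
Let $P\subset\E$ be a $\phi$-stable $E$-subspace of finite dimension $r$, and let $f\in P\cap\OO_K\ps x$.
\begin{enumerate}
\item[(a)] The series $\bar f$ is a root of a nonzero polynomial $\sum_{i=0}^ra_i(x)Y^{q^i}$ with $a_i\in\kappa[x]$.
\item[(b)] For all $s\ge1$, the series $f$ is algebraic modulo $\pi^s$ and $\deg_sf\le q^{rs}$. If $1\in P$, then $\deg_sf\le q^{(r-1)s}$.
\item[(c)] For all $s\ge1$, the coefficients of $f\bmod\pi^s$ form a $p$-automatic sequence.
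\end{enumerate}
\end{proposition}

\begin{proof}
Since $E$ is complete and discretely valued, $P\cap\OO_\E$ has an $\OO_E$-basis $y_1,\dots,y_r$. The $\bar y_i$ are linearly independent over $\kappa(x)$. If $1\in P$, we take $y_1=1$. The span of the $\bar y_i$ contains $\bar f,\bar f^q,\dots,\bar f^{q^r}$, which proves (a).

Let $\mathbf y$ be the column of the $y_i$. Write $\phi(\mathbf y)=B\mathbf y$ and $f=\sum c_iy_i$, with $B$ and the $c_i$ over $\OO_E$. Applying the $\Lambda_j$ to a linear relation among the $\bar y_i^q$ shows that they are independent too. So $B\in\GL_r(\OO_E)$.

We claim that $\phi(Y)=BY$ has exactly $q^{rs}$ solutions over $\OO_{\E^{\ur}}/\pi^s$, all with entries in $\OO_{E^{\ur}}/\pi^s$. We argue by induction from $s=0$. Let $Y\in\OO_{E^{\ur}}^r$ be a solution modulo $\pi^s$. Then $Y+\pi^sZ$ is a solution modulo $\pi^{s+1}$ if and only if
\[
\varepsilon\,(\bar Z_i^{\,q})_i=\bar B\bar Z+w,
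\]
where $\varepsilon\in\kappa^\times$ and $w\in(\kappa(x)^{\sep})^r$ do not depend on $Z$. This system defines a finite scheme of degree $q^r$, which is \'etale because $\bar B$ is invertible. So it has $q^r$ solutions, all defined over $\kappa(x)^{\sep}$. This proves the claim.

The Galois group permutes the solutions, and $\mathbf y$ is one of them. Hence $\deg_sf\le q^{rs}$. If $y_1=1$, the first row of $B$ is $(1,0,\dots,0)$, and the same count gives $q^{(r-1)s}$ solutions with $Y_1=1$. This proves (b).

For (c), we work modulo $\pi^s$. Choose $d\in\OO_K[x]$ with $\bar d\ne0$ such that $dB^{-1}$ and the $dc_i$ are polynomial. Put $u=d^{p^s}$, so that $\phi(u)\equiv u^q$. The vector $\mathbf z=\mathbf y/u$ satisfies
\[
\mathbf z\equiv u^{q-1}B^{-1}\phi(\mathbf z),\qquad f\equiv\sum_i uc_i\,z_i .
\]
Let $\delta$ bound the degrees of the polynomials $uc_i$ and of the entries of $u^{q-1}B^{-1}$. The sums $\sum e_iz_i$ with $e_i\in(\OO_K/\pi^s)[x]$ of degree at most $\delta$ form a finite set. It contains $f$ and is stable under the $\Lambda_j$, because $2\delta/q\le\delta$. As $\sigma$ has finite order, the $q$-kernel of the coefficient sequence is finite. This sequence is thus $q$-automatic, hence $p$-automatic.
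\end{proof}

\subsection{Series of geometric origin}

Let $F$ be a number field. Enlarging it if necessary, we assume that it is Galois over $\Q$.

\begin{theorem}\label{th:main}
Let $f\in F\ps x$ be of geometric origin. There is an integer $c\ge1$ such that the following holds for every prime $\pp$ of $F$ at which the coefficients of $f$ are integral. Let $\kappa$ be the residue field of $\pp$, and $p$ its characteristic.
\begin{enumerate}
\item[(a)] The series $f\bmod\pp$ is a root of a nonzero polynomial $\sum_{i=0}^ca_i(x)Y^{p^i}$ with $a_i\in\kappa[x]$. In particular, its degree is less than $p^c$ and its Galois group embeds in $\GL_c(\F_p)$.
\item[(b)] For every $s\ge1$, the series $f$ is algebraic modulo $\pp^s$, of degree at most $p^{cs}$. Its coefficients modulo $\pp^s$ form a $p$-automatic sequence.
\end{enumerate}
One can take $c=b^2$, with $b\ge1$ as in Proposition~\ref{prop:envelope}.
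\end{theorem}

\begin{proof}
We may assume that $F\subset F'$. Choose $K$ and an embedding $F'\subset K$ inducing $\pp$ on $F$. Let $\LL$ be given by Proposition~\ref{prop:envelope}, and put $D=E\otimes D(\LL)$.

The series $f$ lies in $\OO_K\ps x\subset\E$, and it satisfies its differential equation there. So there is a horizontal map $E\otimes M_f\to\E$ sending $f$ to $f$. Since $E\otimes M_f$ is a subquotient of $D$, we have $f\in\mathcal C(D)$.

By Propositions~\ref{prop:frob} and~\ref{prop:mahler}, after enlarging $K$, the series $f$ lies in a $\varphi$-stable subspace $P\subset\E_K$ of dimension at most $b^2$ over $E_K$. The completion $F_\pp$ is stable under $\sigma$. Moreover $\E_K=K\otimes_{F_\pp}\E_{F_\pp}$ and $E_K=K\otimes_{F_\pp}E_{F_\pp}$. Hence $P\cap\E_{F_\pp}$ is $\varphi$-stable, contains $f$, and has dimension at most $b^2$ over $E_{F_\pp}$.

We conclude by Proposition~\ref{prop:alg}, applied over $F_\pp$ with $q=p$. For the last sentence of (a), note that the roots of the polynomial form an $\F_p$-vector space of dimension at most $c$.
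\end{proof}

The theorem also controls series with factorial growth or decay.

\begin{corollary}\label{cor:twist}
Let $\sum a_kx^k\in\Q\ps x$ be of geometric origin. Let $\ua\in\Q^n$ and $\ub\in\Q^m$, with $n$ and $m$ arbitrary. If
\[
f=\sum_{k\ge0}a_k\frac{(\ua)_k}{(\ub)_k}x^k
\]
lies in $\Z_{(p)}\ps x$, then it is algebraic and $p$-automatic modulo every power of $p$.
\end{corollary}

\begin{proof}
Fix $s$, and put $u_k=p^{sk}(p^{-s})_k=\prod_{j<k}(1+jp^s)$. Multiplying the $k$-th coefficient of $f$ by $u_k^{m-n}$ does not change $f\bmod p^s$. After a rescaling of $x$, the new series is the Hadamard product of $\sum a_kx^k$ with finitely many series $g=\HH((\alpha),(\beta);x)$. With $\vartheta=x\partial$, such a series satisfies
\begin{equation}\label{eq:order1}
(\vartheta+\beta-1)g-x(\vartheta+\alpha)g=\beta-1 .
\end{equation}
The homogeneous equation has the algebraic solution $x^{1-\beta}(1-x)^{\beta-\alpha-1}$, so $g$ is of geometric origin. Series of geometric origin are stable under Hadamard products \cite[Chapter~II]{And89}. Hence Theorem~\ref{th:main} applies to the new series.
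\end{proof}

The case $a_k=1$, $s=1$ is the theorem of \cite{CF26}.

\begin{remark}\label{rem:false}
Geometric origin cannot be replaced by D-finiteness, even for series with integer coefficients. Write $\exp(\arctan x)=\sum a_kx^k$. By \cite[\S2.1.2]{CFV25}, this series is $5$-integral and its reduction modulo $5$ is transcendental. Put $u_k=\prod_{j<k}(1+5j)$. Then $k!\,a_k\in\Z$ and $u_k/k!\in\Z[1/5]$. So $\sum a_ku_kx^k$ is a D-finite series in $\Z\ps x$, with the same reduction modulo $5$.
\end{remark}

\subsection{Hypergeometric series}\label{ssec:hyp}

From now on $K=\Q_p$, and $h=\sum h_kx^k=\HH(\ua,\ub;x)$ lies in $\Z_{(p)}\ps x$. Let $\ua'$ and $\ub'$ be the subtuples of parameters lying in $\Z_{(p)}$. Let $n'$ and $m'$ be their lengths, and put $N=\max(n',m')$. Let $q=p^\ell$, with $\ell\ge1$ minimal, be such that $q\ua'\equiv\ua'$ and $q\ub'\equiv\ub'$ modulo $\Z$, as multisets.

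For $\gamma\in\Z_{(p)}$, Dwork's map $\Dp(\gamma)\in\Z_{(p)}$ is defined by $p\Dp(\gamma)-\gamma\in\{0,\dots,p-1\}$. It induces division by $p$ on $\Z_{(p)}/\Z$, and it does not produce nonpositive integers from other numbers.

We write $a_k\sim b_k$ if $k\mapsto a_k/b_k$ extends to a continuous function $\Z_p\to\Q_p^\times$. This relation is compatible with products, with quotients and with the substitutions $k\mapsto pk+i$. The next lemma is a $p$-adic form of the congruences of \cite[\S3.2]{CF26}.

\begin{lemma}\label{lem:sim}
\begin{enumerate}
\item[(a)] If $u:\Z_p\to1+p\Z_p$ is continuous, then $\prod_{j<k}u(j)\sim1$.
\item[(b)] If $\gamma\in\Q\setminus\Z_{(p)}$, then $(\gamma)_k\sim\gamma^k$.
\item[(c)] If $\gamma\in\Z_{(p)}$ is not a nonpositive integer, then $(\gamma)_{pk}\sim(-p)^k(\Dp(\gamma))_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $p^s$, the function $u$ has a period $p^a$. A product of $p^{a+s}$ consecutive values is then congruent to a $p^s$-th power in $1+p\Z_p$, hence to $1$. This gives (a). For (b), take $u(j)=1+j/\gamma$.

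For (c), exactly one of the numbers $\gamma+pj+i$ with $0\le i<p$ is divisible by $p$, namely $p(\Dp(\gamma)+j)$. Let $-u(j)$ be the product of the others. By Wilson's theorem $u$ takes values in $1+p\Z_p$, and (a) applies.
\end{proof}

\begin{theorem}\label{th:hyp}
The series $1$ and $h$ lie in a $\varphi^\ell$-stable $E$-subspace of $\E$ of dimension at most $N+1$. Consequently,
\[
\deg_sh\le q^{Ns}\qquad\text{for all }s\ge1 .
\]
\end{theorem}

\begin{proof}
The consequence follows from Proposition~\ref{prop:alg}(b), so we prove the first assertion.

By Lemma~\ref{lem:sim}(b), $h_k\sim c^k(\ua')_k/(\ub')_k$ for some $c\in\Q^\times$. By \cite[\S2.1]{CF26},
\[
\lim_{k\to\infty}\frac{\val_p(h_k)}k=\val_p(c)+\frac{n'-m'}{p-1}.
\]
This limit is nonnegative because $h$ is integral. If it is positive, then $h\in E$ and we are done. We assume that it is zero. Then $c^{p-1}(-p)^{n'-m'}$ is the $(p-1)$-th power of a unit, so it lies in $1+p\Z_p$.

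Let $t_k=c^k(\mathbf a)_k/(\mathbf b)_k$, with $p$-integral tuples $\mathbf a$ and $\mathbf b$ of lengths $n'$ and $m'$. From $(\gamma)_{pk+i}=(\gamma)_i(\gamma+i)_{pk}$ and Lemma~\ref{lem:sim}(a) and (c), we get
\begin{equation}\label{eq:dwork}
t_{pk+i}\sim c^k\,\frac{(\Dp(\mathbf a+i))_k}{(\Dp(\mathbf b+i))_k}\qquad(0\le i<p).
\end{equation}

Let $T$ be the set of series $\HH(\mathbf a,\mathbf b;cx)$ that have $p$-adically bounded coefficients and satisfy $\mathbf a\equiv\ua'$ and $\mathbf b\equiv\ub'$ modulo $\Z$. Let $Q\subset\E$ be the $E$-span of $1$ and of all $\vartheta^jt$, for $t\in T$ and $j\ge0$. We claim that $\dim_EQ\le N+1$.

Take finitely many $t\in T$. Choose an integer $e\ge 0$ bounding the absolute values of the entries of the corresponding $\mathbf a-\ua'$ and $\mathbf b-\ub'$. Put $t^*=\HH(\ua',\ub'+2e;cx)$. The tuples $(\mathbf a+e)-\ua'$ and $(\ub'+2e)-(\mathbf b+e)$ consist of nonnegative integers, so $t_{k+e}/t^*_k$ is a polynomial in $k$. Hence our series $t$ and their derivatives lie in the $\Q(x)$-span, inside $\Q\ls x$, of $1$ and the derivatives of $t^*$. This span has dimension at most $N+1$, because
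\[
\Big(\prod_j(\vartheta+\beta'_j+2e-1)-cx\prod_i(\vartheta+\alpha'_i)\Big)t^*
\]
is a constant. Any $N+2$ of the generators of $Q$ therefore satisfy a nontrivial linear relation over $\Q[x]$. Such a relation also holds in $\E$, which proves the claim.

Let $g$ be $h$, or any series obtained from $h$ by applying a sequence of the operators $\Lambda_0,\dots,\Lambda_{q-1}$. Its coefficients are bounded. By \eqref{eq:dwork} and the definition of $q$, we have $g=\sum\eta(k)t_kx^k$ with $t\in T$ and $\eta$ continuous on $\Z_p$. By Mahler's theorem, $\eta$ is a uniform limit of polynomials $\eta_\nu$. Thus $g=\lim\eta_\nu(\vartheta)t$ lies in the closed space $Q$.

Let $P\subset Q$ be the $E$-span of $1$ and of all these series $g$. By \eqref{eq:sections}, $P$ is contained in the $E$-span of $\varphi^\ell(P)$. The latter has dimension at most $\dim_EP$, so the two spaces are equal. Hence $P$ is stable under $\varphi^\ell$.
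\end{proof}

\subsection{Optimality}\label{ssec:opt}

\begin{proposition}\label{prop:opt}
Let $q=p^\ell\ge5$ and let $N\ge1$ be prime to $p$. Put $a=1$ if $p$ is odd and $a=2$ if $p=2$. Put $\alpha=\frac a{q-1}$ and $\beta=\frac{a+1}{q-1}$. Then
\[
h=\HH\Big(\big(\tfrac{\alpha+i}N\big)_{0\le i<N},\ \big(\tfrac{\beta+i}N\big)_{0\le i<N};\ x\Big)
\]
lies in $\Z_{(p)}\ps x$, has invariants $N$ and $q$, and satisfies $\deg_sh=q^{Ns}$ for all $s\ge1$.
\end{proposition}

\begin{proof}
All parameters are $p$-integral. A power of $p$ permutes both families modulo $\Z$ if and only if it fixes $\alpha$ and $\beta$ modulo $\Z$, that is, if and only if it is a power of $q$. So the invariants are $N$ and $q$. Let $g=\sum g_kx^k=\HH((\alpha),(\beta);x)$. Then $h_k=g_{Nk}$, so that
\[
N\,h(x^N)=\sum_{\zeta^N=1}g(\zeta x).
\]

\emph{Step 1: $g$ is integral and $\bar g$ is not rational.}
Let $A_r$ and $B_r$ be the residues of $-\alpha$ and $-\beta$ in $[0,p^r)$. In $\Z_p$ we have $-\alpha=a(1+q+q^2+\cdots)$ and $-\beta=(a+1)(1+q+q^2+\cdots)$. By the choice of $a$, each base-$p$ digit of $-\alpha$ is at most the corresponding digit of $-\beta$. So $A_r\le B_r$. Counting the factors of $(\alpha)_k$ and $(\beta)_k$ that are divisible by $p^r$ gives
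\[
\val_p(g_k)=\#\{r\ge1:\ A_r<(k\bmod p^r)\le B_r\}.
\]
Thus $g$ and $h$ are integral. Moreover $\bar g_k\ne0$ for $k=A_{\ell j}$, while $\bar g_k=0$ for the next $(q^j-1)/(q-1)$ values of $k$. So the sequence $(\bar g_k)$ is not ultimately periodic, and $\bar g\notin\Fbar(x)$.

\emph{Step 2: the Galois action.}
Let $\OO$ be the completion of $\OO_{E^{\ur}}$ and let $W=W(\Fbar)\subset\OO$. The absolute Galois group $G$ of $\Fbar(x)$ acts on $\OO$ and commutes with $\partial$. The kernel of $\partial$ on $\OO$ is $W$. Indeed, if $\partial z=0$, then all Hasse derivatives of $\bar z$ vanish, so $\bar z\in\Fbar$; one then subtracts a lift, divides by $p$ and repeats.

For $\zeta^N=1$, put $g_\zeta=g(\zeta x)$. It lies in $\OO$ by Theorem~\ref{th:hyp}. Choose $y_\zeta\in\OO^\times$ with
\[
y_\zeta^{\,q-1}=x^{q-2-a}(1-\zeta x)^{2-q}.
\]
The series $g_\zeta$ solves \eqref{eq:order1} with $x$ replaced by $\zeta x$, and $y_\zeta$ solves the associated homogeneous equation. For $\tau\in G$ we therefore have
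\[
\tau(y_\zeta)=\chi_\zeta(\tau)\,y_\zeta,\qquad
\tau(g_\zeta)=g_\zeta+c_\zeta(\tau)\,y_\zeta,
\]
where $\chi_\zeta:G\to\mu_{q-1}$ is a character and $c_\zeta:G\to W$ is a continuous cocycle for $\chi_\zeta$.

The inertia group at $x=\zeta^{-1}$ maps onto $\mu_{q-1}$ under $\chi_\zeta$, and trivially under the other characters. So $\chi=(\chi_\zeta)_\zeta$ maps $G$ onto $\mu_{q-1}^N$. In particular, the $\bar y_\zeta$ are linearly independent over $\Fbar$.

Let $H=\ker\chi$. The map $c=(c_\zeta)_\zeta$ is a homomorphism on $H$, and $c(\tau\eta\tau^{-1})=\chi(\tau)c(\eta)$ for $\eta\in H$. Hence $c(H)\subset W^N$ is a module over the $\Z_p$-algebra generated by $\mu_{q-1}^N$. This algebra is $W(\F_q)^N$, because $\omega-1$ is a unit for every $\omega\ne1$ in $\mu_{q-1}$. It follows that
\[
c(H)=\bigoplus_\zeta c_\zeta(H),
\]
and that each $c_\zeta(H)$ is a $W(\F_q)$-module.

\emph{Step 3: counting conjugates.}
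Suppose that $c_\zeta(H)\subset pW$ for some $\zeta$. Then $\bar c_\zeta$ is a cocycle on $G/H$. This group has order prime to $p$, so $\bar c_\zeta$ is a coboundary. Hence $\bar g_\zeta-\gamma\bar y_\zeta\in\Fbar(x)$ for some $\gamma\in\Fbar$. As $0<q-2-a<q-1$, we have $\bar y_\zeta\notin\Fbar\ls x$. So $\gamma=0$, which contradicts Step~1.

Each $c_\zeta(H)$ thus contains a unit of $W$, and $c(H)$ has at least $q^{Ns}$ classes modulo $p^s$. Since the $\bar y_\zeta$ are independent, $\sum_\zeta g_\zeta=Nh(x^N)$ has at least $q^{Ns}$ conjugates modulo $p^s$. Substituting $x^N$ for $x$ cannot increase the number of conjugates, so $\deg_sh\ge q^{Ns}$. Theorem~\ref{th:hyp} gives the reverse inequality.
\end{proof}

We do not know whether the bound of Theorem~\ref{th:hyp} is attained for every $N$ divisible by $p$. We also make no claim that the exponent $b^2$ of Theorem~\ref{th:main} is optimal.

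\end{document}
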